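\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cR}{\mathcal R}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{\textbf{Periodic wave maps into Riemannian manifolds without symmetries}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small\emph{Keywords:} wave maps, periodic solutions, complete resonance, small divisors.
\emph{MSC:} 35L71, 35B10, 37K55, 58E20.}

\section{Introduction}

We construct smooth time-periodic solutions of the wave map equation
\begin{equation}\label{WM}
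\nabla_tU_t-\nabla_xU_x=0,\qquad U:\R\times[0,\pi]\to N,
\end{equation}
where $(N,g)$ is a smooth Riemannian manifold of dimension $n\ge2$. The ends are either fixed or free:
\[
\text{(D)}\quad U(t,0)=U(t,\pi)=p_0,\qquad\qquad
\text{(N)}\quad U_x(t,0)=U_x(t,\pi)=0 .
\]
In case (N) a periodic solution extends by reflection to a harmonic map from a Lorentzian torus. We assume no symmetry of $N$. The frequencies of our solutions fill a set of one-sided density one at $\om=1$.

The Cauchy problem for wave maps in one space dimension is globally solvable for every complete target \cite{Gu}. Much less is known about periodic solutions. Every target has solutions of rank one, namely geodesics composed with linear waves. Solutions of rank two that are periodic in space or in time have been obtained for spheres and symmetric spaces by integrable methods \cite{Po,SS,TU}, and by reduction to an ODE along a group of rotations, as for the spinning strings of \cite{GKP}. To our knowledge, the existence of time-periodic solutions of rank two has remained open for targets without such structure, even for surfaces.

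The linearization of \eqref{WM} at a constant map is $u_{tt}=u_{xx}$, so the problem is completely resonant. For scalar equations $u_{tt}-u_{xx}=f(u)$, a non-degenerate solution of the ``$0$th order bifurcation equation'' yields periodic solutions for a null set of frequencies \cite{BP}, and in fact for a set of asymptotically full measure \cite{GMP,BB}. These results allow no derivatives in the nonlinearity. The results on derivative wave equations in \cite{Bo,BBP} concern scalar equations with positive mass, and \cite{BBP} gives massless examples with no non-constant periodic solution. The completely resonant problems with derivatives solved in \cite{IPT,Ba} are also scalar. There the linearized operator is conjugated to constant coefficients up to lower order terms.

For \eqref{WM} the first order terms of the linearized operator form a connection with values in $\mathfrak{so}(n)$. When $n\ge3$ such terms need not be reducible to constants along the characteristics \cite{El}. We do not reduce them. We show instead, by a pigeonhole argument, that there are many windows of time frequencies across which almost nothing is transmitted. An $L^2$ bound for the inverse then suffices for a Nash--Moser iteration.

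\subsection{Main results}

Let $R$ be the curvature tensor and put $\cR(a\wedge b,c\wedge d):=R(a,b,d,c)$. Our sign convention is that a plane $\sigma$ with orthonormal basis $e_1,e_2$ has sectional curvature $K(\sigma)=\cR(e_1\wedge e_2,e_1\wedge e_2)$. To a bivector $\beta$ we associate the skew-symmetric map $\Omega_\beta$ given by $g(\Omega_\beta a,b)=\cR(\beta,a\wedge b)$.

We call $\sigma_0=\operatorname{span}(e_1,e_2)\subset T_{p_0}N$ \emph{admissible} if $K_0:=K(\sigma_0)\ne0$ and
\begin{itemize}
\item[(H1)] $\sigma_0$ is a non-degenerate critical point of $K$, on the Grassmannian $\mathrm{Gr}_2(T_{p_0}N)$ in case (D), and on the bundle $\mathrm{Gr}_2(TN)$ in case (N);
\item[(H2)] $ikK_0$ is not an eigenvalue of $\Omega:=\Omega_{e_1\wedge e_2}$ for any integer $k\ge2$.
\end{itemize}

\begin{theorem}\label{main}
Let $\sigma_0$ be admissible and let $s:=\operatorname{sign}K_0$. There is a Borel set $\mathcal W\subset\{s(\om-1)>0\}$ of irrational numbers, with
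\begin{equation}\label{meas}
\operatorname{meas}\{\om\notin\mathcal W:\ 0<s(\om-1)<\e\}=O(\e^4)\qquad(\e\to0),
\end{equation}
such that for every $\om\in\mathcal W$ equation \eqref{WM} has a $C^\infty$ solution of period $2\pi/\om$ of the form
\begin{equation}\label{shape}
U(t,x)=\exp_{p_0}\Big(\sqrt{\tfrac{2(\om^2-1)}{K_0}}\ \varphi(x)\,
(e_1\cos\om t+e_2\sin\om t)+O(|\om-1|)\Big).
\end{equation}
Here $\varphi=\sin$ in case (D), $\varphi=\cos$ in case (N), and the remainder is estimated in $C^1$. In particular $dU$ has rank two near $x=\pi/4$.
\end{theorem}

\begin{corollary}[Fixed ends]\label{cor1}
Problem (D) has such a family at every point of non-zero curvature of every surface. It also has one at every point of a $3$-manifold where the Ricci tensor has three distinct eigenvalues.
\end{corollary}

\begin{corollary}[Multiplicity]\label{cor2}
Let $N$ be closed. In each conformal class there is a $C^\infty$ open and dense set of metrics with the following property. For almost every $T>0$ there are infinitely many smooth contractible wave maps
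\[
(\R/T\Z)\times(\R/2\pi\Z)\to N,
\]
with pairwise different images, each of rank two on an open set.
\end{corollary}

\begin{proof}[Proof of the corollaries]
At a critical plane $\cR(e_1\wedge e_2,e_i\wedge a)=0$ for $i=1,2$ and $a\perp\sigma_0$. Hence $\Omega$ preserves $\sigma_0$, where its eigenvalues are $\pm iK_0$, and it preserves $\sigma_0^\perp$. Thus (H2) is automatic for $n\le3$. In case (D), (H1) is empty for $n=2$. For $n=3$ we have $K(\nu^\perp)=\frac12\mathrm{Scal}-\mathrm{Ric}(\nu,\nu)$ for unit vectors $\nu$. This function has three non-degenerate critical points with distinct values. Corollary \ref{cor1} follows.

Let $N$ be closed. The metrics for which $K$ is a Morse function on $\mathrm{Gr}_2(TN)$ form an open set. To prove density, note that the derivative of $K$ along $e^{2\tau f}g$ at $\tau=0$ is $-2fK-\operatorname{tr}_\sigma\nabla^2f$. Take normal coordinates $y$ in which $\sigma=\operatorname{span}(\partial_1,\partial_2)$. The differentials of this expression at $\sigma$ span the vertical covectors for $f=y_iy_j$, $i\le2<j$, and the horizontal ones for $f=y_1^2y_k$, $1\le k\le n$. By compactness finitely many $f$ suffice for all $\sigma$. Sard's theorem gives density.

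A Morse function $K$ is not identically zero. Let $\sigma_0$ maximize $|K|$. Berger's inequality (see \cite{Kar}) states that
$|R(e_1,e_2,a,b)|\le\frac23(\max K-\min K)$ for orthonormal $e_1,e_2,a,b$.
So the eigenvalues of $\Omega$ on $\sigma_0^\perp$ have modulus at most $\frac43|K_0|$, and $\sigma_0$ is admissible for (N).

The even $2\pi$-periodic extension of $U$ in $x$ is smooth (see Section \ref{iter}). For positive integers $k,m$, the wave map $U(mt,mx)$ has the period $2\pi k/(m\om)$. As $k,m$ and $\om\in\mathcal W\cap(1-1/i,1+1/i)$ vary, these periods form a set of positive measure invariant under positive rational dilations. By Lebesgue's density theorem this set has full measure. Intersecting over $i$, we get for almost every $T$ a sequence of solutions whose images have positive diameters tending to $0$.
\end{proof}

\begin{remark}
Some hypothesis on the curvature is needed. If $N$ is flat and $T/2\pi$ is irrational, every contractible $T$-periodic wave map is constant. We do not know whether Corollary \ref{cor2} holds for every non-flat metric.
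\end{remark}

\begin{remark}
In case (N) the functions $|U_t\pm U_x|$ are constant along characteristics, which are dense in the torus. By evenness they equal the same constant $c$. So $(ct,U)$ is a weakly conformal solution in $(\R\times N,-dt^2+g)$, that is, a periodically spinning relativistic string in a space with no rotational symmetry.
\end{remark}

We now set up the proof. We use normal coordinates at $p_0$ and normalize the period to $2\pi$. We put $\T:=\R/2\pi\Z$ and
\[
\om^2=1+s\lambda,\qquad\lambda=\delta^2 .
\]
The symbol $\la\cdot\ra$ denotes the average over $\T\times(0,\pi)$ or over $\T$. We write $(u,h):=\la u\cdot h\ra$, with norm $\|\cdot\|$. All unknowns satisfy the boundary conditions. The kernel of $\square:=\partial_t^2-\partial_x^2$ is $V$ in case (D) and $\R^n\oplus V$ in case (N), where
\[
V:=\{v=\eta(t+x)\mp\eta(t-x):\ \eta\in C^\infty(\T,\R^n),\ \la\eta\ra=0\}.
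\]
The upper sign refers to (D).

Let $E(p):=g(p)^{-1/2}$, whose columns are an orthonormal frame at $p$. Let $\cR_p$ be the curvature at $p$ in this frame. We shall see that the leading part of the action is
\[
\Phi_0(p,\eta):=s\la|\eta'|^2\ra-\cR_p(\beta,\beta),\qquad\beta:=\la\eta\wedge\eta'\ra .
\]
Here and below $p=0$ is fixed in case (D). The $0$th order bifurcation equation $d\Phi_0=0$ consists of the integro-differential equation $s\eta''=2\Omega_\beta\eta'$ and, in case (N), of $\partial_p\cR_p(\beta,\beta)=0$. Let $v_0\in V$ correspond to
\[
\eta_0(\theta):=\gamma(e_1\cos\theta+e_2\sin\theta),\qquad\gamma^2:=s/(2K_0).
\]

\begin{proposition}\label{nondeg}
The point $(0,\eta_0)$ is critical for $\Phi_0$, and the kernel of the Hessian is spanned by $(0,\eta_0')$.
\end{proposition}

This kernel comes from time translations. To remove it we put $\ell(u):=(u,\partial_tv_0)$ and use the modified action
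\[
S(u):=\tfrac12\la\om^2g_u(u_t,u_t)-g_u(u_x,u_x)\ra+\tfrac\lambda2\ell(u)^2 .
\]
With $\Gamma_u$ denoting the Christoffel symbols, its negative $L^2$ gradient is
\[
F(\lambda,u):=g(u)\big[\om^2(u_{tt}+\Gamma_u(u_t,u_t))-u_{xx}-\Gamma_u(u_x,u_x)\big]
-\lambda\ell(u)\partial_tv_0 .
\]
Translation invariance gives $(F,u_t)=-\lambda\ell(u)\ell(u_t)$. If $u=\delta v_0+O(\delta^2)$ in $C^1$, then $\ell(u_t)\ne0$. Hence such a zero of $F$ has $\ell(u)=0$, and $u(\om t,x)$ solves \eqref{WM}. After a time translation it has the form \eqref{shape}.

Non-degeneracy is used only through the next statement. In it, $O(\delta^j)$ means $\delta^j$ times a smooth function of $(\delta,t,x)$.

\begin{proposition}\label{formal}
Let $m\ge12$. For every $f\in C^\infty(\T\times[0,\pi],\R^n)$ there is a smooth family $u^f(\delta)$, defined for $\delta$ near $0$, such that
\[
u^f=\delta v_0+O(\delta^2),\qquad u^f-u^0=O(\delta^6),\qquad
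F(\delta^2,u^f)=\delta^{10}f+O(\delta^m).
\]
\end{proposition}

\section{The bifurcation equation}

Let $\kappa_p(y):=\exp_p(E(p)y)$. We look for $u=\kappa_p(\delta w)$, with $\la w\ra=0$ in case (N).

\begin{lemma}\label{dev}
We have
\[
\delta^{-4}S(\kappa_p(\delta w))=\frac1{2\delta^2}\la|w_t|^2-|w_x|^2\ra+\Psi(\delta,p,w),
\]
where $\Psi$ is smooth across $\delta=0$. For $v\in V$,
\[
\Psi(0,p,v)=\Phi_0(p,\eta)+\tfrac12\ell(E(p)v)^2 .
\]
\end{lemma}

\begin{proof}
In the chart $\kappa_p$ the metric at $y$ is $a\cdot b-\frac13R_p(y,a,b,y)+O(|y|^3)$. Moreover $\ell$ vanishes on constants. This gives the first claim, with
\[
\Psi(0,p,w)=\tfrac s2\la|w_t|^2\ra-\tfrac16\la R_p(w,w_t,w_t,w)-R_p(w,w_x,w_x,w)\ra
+\tfrac12\ell(E(p)w)^2 .
\]
Let $v=a+b$ with $a=\eta(t+x)$ and $b=\mp\eta(t-x)$. The integrands are even in $x$, so we may average over $t+x$ and $t-x$ independently. The first term is $s\la|\eta'|^2\ra$. The second is
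\[
-\tfrac23\la R_p(v,a',b',v)\ra=-\tfrac23\la R_p(a,a',b',b)+R_p(b,a',b',a)\ra .
\]
Since $\la a\otimes a'\ra$ is antisymmetric, the Bianchi identity gives
\[
\la R_p(b,a',b',a)\ra=\tfrac12\la R_p(b,a',b',a)-R_p(b,a,b',a')\ra
=\tfrac12\la R_p(a,a',b',b)\ra .
\]
Finally $\la R_p(a,a',b',b)\ra=\cR_p(\beta,\beta)$.
\end{proof}

\subsection{Non-degeneracy of $\eta_0$}

As for the scalar averaged equations of \cite{BaB}, the linearization is an ordinary differential operator plus a term of finite rank. Here the latter involves only $p$ and the first harmonic.

\begin{proof}[Proof of Proposition \ref{nondeg}]
For $\eta=\sum_{k\ge1}(a_k\cos k\theta+b_k\sin k\theta)$ we have
\[
\la|\eta'|^2\ra=\tfrac12\sum k^2(|a_k|^2+|b_k|^2),\qquad\beta=\sum k\,a_k\wedge b_k .
\]
So the harmonics $k\ge2$ do not contribute to $d\Phi_0$ at $(0,\eta_0)$, and they decouple at second order. The $k$th one contributes
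\begin{equation}\label{block}
\frac{sk}2\Big[k(|a_k|^2+|b_k|^2)-\frac2{K_0}\,\Omega a_k\cdot b_k\Big].
\end{equation}
The form in brackets has eigenvalues $k\pm\nu/K_0$, where $\pm i\nu$ are the eigenvalues of $\Omega$. It is non-degenerate by (H2).

A first harmonic near $\eta_0$ spans a plane $\sigma$ at $p$. Identify $\sigma$ with $\mathbb C$ by a smoothly varying orthonormal frame, and write the harmonic as $c_+e^{i\theta}+c_-e^{-i\theta}$. Then $(p,\sigma,c_+,c_-)$ are local coordinates, and
\[
\Phi_0=s(|c_+|^2+|c_-|^2)-K(p,\sigma)(|c_+|^2-|c_-|^2)^2 .
\]
Since $\sigma_0$ is critical for $K$, this equals, up to terms of third order,
\[
\frac1{4K_0}-K_0(|c_+|^2-\gamma^2)^2+2s|c_-|^2-\gamma^4\big(K(p,\sigma)-K_0\big).
\]
So the point is critical, and by (H1) the only null direction is $\arg c_+$.
\end{proof}

\subsection{Approximate solutions}

\begin{proof}[Proof of Proposition \ref{formal}]
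The function $\ell(E(p)v)$ vanishes at $(0,v_0)$ and involves only $p$ and the first harmonic. Its differential is non-zero on $(0,\partial_tv_0)$. By Proposition \ref{nondeg}, $(0,v_0)$ is therefore a critical point of $\Psi(0,p,v)$ with injective Hessian. The blocks \eqref{block} have inverses of size $O(k^{-2})$, so this Hessian is bijective on smooth functions.

Let $W$ be the orthogonal complement of $\ker\square$, and let $\Pi_V,\Pi_W$ be the orthogonal projections. They preserve smoothness. For smooth $h\in W$ the equation $\square z=h$ has a unique smooth solution $z\in W$ satisfying the boundary conditions. Indeed, the time Fourier coefficients solve $-z_l''-l^2z_l=h_l$, so $\|z_l\|\le\|h_l\|$. The ODE then bounds the $x$-derivatives of $z_l$ with polynomial loss in $l$.

Put $\Psi^f:=\Psi+\delta^6(f,\kappa_p(\delta w))$ and $w=v+\delta^2z$, with $v\in V$ and $z\in W$. By Lemma \ref{dev}, the critical point equations for $\delta^{-4}(S(u)+\delta^{10}(f,u))$ are
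\begin{equation}\label{LS}
\partial_p\Psi^f=0,\qquad\Pi_V\nabla_w\Psi^f=0,\qquad\square z=\Pi_W\nabla_w\Psi^f .
\end{equation}
The first equation is absent in case (D). At $\delta=0$ the system is solved by $p=0$, $v=v_0$ and a unique $z$. Its linearization there is triangular, with bijective diagonal blocks. Thus \eqref{LS} has a unique formal power series solution in $\delta$ with this constant term and smooth coefficients.

The terms of order less than $6$ do not depend on $f$. For $f=0$ the system and the constant term are invariant under $(\delta,w(t,x))\mapsto(-\delta,-w(t+\pi,x))$. So $p$ is even in $\delta$, and $p=O(\delta^2)$.

Truncate the series at order $m$ and let $u^f:=\kappa_p(\delta w)$. Put $e:=F(\delta^2,u^f)-\delta^{10}f$. The gradients of the functional in $w$ and in $p$ are
\[
-\delta^{-3}(D_y\kappa)^Te\qquad\text{and}\qquad-\delta^{-4}\la(D_p\kappa)^Te\ra .
\]
In case (D) this gives $e=O(\delta^m)$. In case (N) it gives $(D_y\kappa)^Te=c(\delta)+O(\delta^m)$ with $c(\delta)\in\R^n$, and $\la(D_p\kappa)^Te\ra=O(\delta^m)$. Both matrices equal $\mathrm{Id}+O(\delta)$, so $c=O(\delta^m)$ as well.
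\end{proof}

\section{The linearized operator}

Let $\e$ be small and let $\lambda\in\Lambda:=[\e,2\e]$. Fix $m=12000$ and put $\bar u(\lambda):=u^0(\sqrt\lambda)$. We have not optimized any exponent. We write $\|\cdot\|_1$ for the norm of $H^1(\T\times(0,\pi))$, and $|\cdot|_r$ for that of $H^r(\T;H^2(0,\pi))$. For a set $I$, $P_I$ is the projection on the time frequencies $l\in I$, and $P_M:=P_{[-M,M]}$. In linear estimates functions may be complex valued.

A $C^1$ curve $u(\lambda)$ satisfying the boundary conditions is called \emph{controlled} if
\begin{equation}\label{contr}
|u-\bar u|_{220}+|\partial_\lambda(u-\bar u)|_{220}\le\e^3\qquad\text{on }\Lambda .
\end{equation}
Constants will not depend on $\e$, on $M$, or on the controlled curve.

The operator $L:=E(u)\,D_uF(\lambda,u)\,E(u)$ is symmetric, because $F$ is a gradient. Multiplication by $E(u)$ preserves the boundary conditions. Direct differentiation gives
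\[
L=\om^2\partial_t^2-\partial_x^2+B,\qquad
B\xi=2\om^2A_0\xi_t-2A_1\xi_x+A_2\xi-\lambda(\xi,\chi)\chi,
\]
where $\chi:=E(u)\partial_tv_0$. The matrices
\[
A_0=E^{-1}\big(\partial_tE+\Gamma_u(u_t,E\,\cdot)\big),\qquad
A_1=E^{-1}\big(\partial_xE+\Gamma_u(u_x,E\,\cdot)\big)
\]
represent the connection in the orthonormal frame $E=E(u)$, so they are skew-symmetric. In case (N), $A_1=0$ at $x=0,\pi$. The matrix $A_2$ is a smooth function of $\lambda$ and of the $2$-jet of $u$, affine in the second derivatives.

In normal coordinates all the $A_i$ vanish to second order at the zero jet. Since $u=O(\e^{1/2})$ and $\partial_\lambda u=O(\e^{-1/2})$, we get $A_i=O(\e)$ and $\partial_\lambda A_i=O(1)$. These bounds hold in $H^{218}(\T;H^1)$ for $i=0,1$, and in $H^{218}(\T;L^2)$ for $i=2$. Using $H^1(0,\pi)\subset L^\infty$, we obtain
\begin{equation}\label{decay}
\|P_IBP_J\xi\|\le\frac{C\e\,\|\xi\|_1}{(1+\dist(I,J))^{210}},\qquad
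\|\partial_\lambda B\,\xi\|\le C\|\xi\|_1 .
\end{equation}
For the rank one term, note that one of $I,J$ is at distance at least $\frac12\dist(I,J)$ from $0$.

\subsection{Small eigenvalues}

On the range of $P_M$ in $L^2$, the operator $L_M:=P_MLP_M$ is self-adjoint and bounded below, with compact resolvent. Its domain does not depend on $\lambda$.

\begin{proposition}\label{eigen}
Let $u$ be controlled and $M\ge\e^{-11}$. Let $\mathcal B_M(u)$ be the set of $\lambda\in\Lambda$ for which $L_M$ has an eigenvalue $\mu$ with $|\mu|<M^{-4}$. Then $\mathcal B_M(u)$ is a union of at most $CM^2$ intervals, of total length at most $CM^{-2}$.
\end{proposition}

\begin{proof}
Let $L_M\xi=\mu\xi$ with $\xi$ real, $\|\xi\|=1$ and $|\mu|<M^{-4}$. We first show that
\begin{equation}\label{high}
\|\xi\|_1\to\infty\quad\text{as }\e\to0,\quad\text{uniformly in }u,M,\lambda,\xi .
\end{equation}
Fix a smooth $f$ and put $h:=\delta^{-10}(u^f-u^0)$. By Proposition \ref{formal} and Taylor's formula, $|h|_3\le C_f\e^{-2}$ and $D_uF(\lambda,\bar u)h=f+O_f(\e)$. By \eqref{contr}, $\zeta:=E(u)^{-1}h$ then satisfies $\|L\zeta-f\|\le C_f\e$. On the other hand,
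\[
|(\xi,L\zeta)|=|\mu(\xi,\zeta)+(\xi,B(1-P_M)\zeta)|\le C_fM^{-1}\e^{-2}.
\]
Hence $|(\xi,f)|\le C_f\e$ for each smooth $f$. If \eqref{high} failed, Rellich's theorem would produce a unit vector of $L^2$ orthogonal to all smooth functions. This proves \eqref{high}.

By \eqref{decay} and the eigenvalue equation,
\[
\|\xi_x\|^2=\om^2\|\xi_t\|^2+O(\|\xi\|_1),\qquad
s(\partial_\lambda L\,\xi,\xi)=-\|\xi_t\|^2+O(\|\xi\|_1).
\]
With \eqref{high} this gives $s(\partial_\lambda L\,\xi,\xi)\le-1$.

The ordered eigenvalues $\mu_i(\lambda)$ are locally Lipschitz. Where $\mu_i'$ exists, it equals $(\partial_\lambda L\,\xi,\xi)$ for some unit eigenfunction $\xi$ (apply \cite[Theorem II.5.4]{Ka} on a spectral subspace). So $s\mu_i'\le-1$ almost everywhere on $\{|\mu_i|<M^{-4}\}$. This set is therefore an interval of length at most $2M^{-4}$. Finally $(L_M\xi,\xi)\ge\frac12\|\xi_x\|^2-CM^2\|\xi\|^2$, so by the min-max principle only indices $i\le CM^2$ occur.
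\end{proof}

\subsection{Barriers}

In this subsection $u$ is controlled, $M\ge\e^{-11}$, and $\lambda$ is such that
\begin{equation}\label{DC}
\dist(\om l,\Z)\ge\e^2l^{-2}\qquad\text{for }1\le l\le M .
\end{equation}
A \emph{window} of length $q$ is a set of $q$ consecutive integers. The functions $\xi$ are trigonometric polynomials in $t$ whose coefficients lie in $H^2(0,\pi)$ and satisfy the boundary conditions. Put
\[
q_0:=\lfloor1/(10\e)\rfloor,\qquad q_{i+1}:=q_i^2,\qquad C_1:=n+40 .
\]

\begin{lemma}\label{window}
Let $q\ge q_0$, $q^{10}\le M$ and $l_0\ge q^{10}$. There is a window $I\subset[l_0,l_0+C_1q]$ of length $q$ such that
\[
\|\xi\|_1\le Cq^4\|P_IL\xi\|\qquad\text{whenever }\xi=P_I\xi .
\]
\end{lemma}

\begin{proof}
Put $A_\pm:=\om A_0\pm A_1$ and $D_\pm:=\om\partial_t\pm\partial_x+A_\pm$. Apart from the rank one term, $D_+D_-$ and $D_-D_+$ differ from $L$ by multiplication operators with coefficients bounded in $L^\infty_tL^2_x$.

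Let $I\subset[l_0,\infty)$ be a window of length $q$. Let $\xi=P_I\xi$ and $Z_\pm:=P_ID_\pm\xi$. Since $\|\xi\|\le\|\xi\|_1/l_0$, we have
\[
\|\xi\|_{L^2_tL^\infty_x}\le C\|\xi\|^{1/2}\|\xi\|_1^{1/2}\le Cq^{-5}\|\xi\|_1 .
\]
Also $P_ID_\mp(1-P_I)D_\pm\xi=P_IA_\mp(1-P_I)A_\pm\xi$. Therefore
\begin{equation}\label{Z}
\|P_ID_\mp Z_\pm\|\le\|P_IL\xi\|+Cq^{-5}\|\xi\|_1,\qquad
\|\xi\|_1\le C(\|Z_+\|+\|Z_-\|).
\end{equation}

At $x=0,\pi$ we have $Z_-=\iota Z_+$, with $\iota=-1$ in case (D) and $\iota=1$ in case (N). We unfold the interval by setting
\[
(Z,A)(t,x):=\begin{cases}(Z_-,A_+)(t,x),&0<x<\pi,\\
(\iota Z_+,A_-)(t,-x),&-\pi<x<0.\end{cases}
\]
Then $Z$ is $H^1$ on the circle $x\in\T$. The first inequality in \eqref{Z} bounds $T_IZ$, where
\[
T_I:=-iP_I(\om\partial_t+\partial_x+A)P_I .
\]
This operator has the form $-i\partial_x+H(x)$, with $H$ a bounded Hermitian matrix of size $nq$. It is self-adjoint. Its spectrum is determined by the eigenvalues of the monodromy matrix, and so consists of at most $nq$ classes modulo $\Z$.

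Multiplication by $e^{ilt}$ shows that $T_{I+l}$ is unitarily equivalent to $T_I+\om l$. By \eqref{DC}, the $nq+1$ points $-\om l$, $0\le l\le nq$, are separated modulo $\Z$ by $d:=\e^2(nq)^{-2}$, and $d\ge cq^{-4}$ because $q\ge q_0$. One of these points is thus at distance at least $d/2$ from the spectrum of $T_I$.

Start from the first window in $[l_0,\infty)$ and translate it by this $l$. For the new window $\|T_I^{-1}\|\le Cq^4$. Then \eqref{Z} gives $\|\xi\|_1\le Cq^4\|P_IL\xi\|+Cq^{-1}\|\xi\|_1$, and the last term is absorbed.
\end{proof}

We call a window $I$ of length $q$, with middle third $I^\circ$, a \emph{barrier} if
\[
\|P_{I^\circ}\xi\|_1\le q^{10}\|P_IL\xi\|+q^{-200}\|\xi\|_1\qquad\text{for all }\xi .
\]
Since $L$ is real, $-I$ is then a barrier too. If $I_1,I_2$ are disjoint barriers of length $q$ and $J$ is the window joining their midpoints, then
\begin{equation}\label{cut}
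\|[L,P_J]\xi\|\le C\big(q^{10}\|P_{I_1\cup I_2}L\xi\|+q^{-200}\|\xi\|_1\big).
\end{equation}
Indeed $[L,P_J]=P_{J^c}BP_J-P_JBP_{J^c}$. On $P_{I_1^\circ\cup I_2^\circ}\xi$ we use the definition of a barrier. Every other frequency has to move by at least $q/7$ to cross an endpoint of $J$, and there we use \eqref{decay}.

The next lemma is a multiscale argument of the kind introduced in \cite{FS}. See \cite{CW} for its use with periodic solutions, and \cite{BB2} for polynomial decay combined with eigenvalue variation. Here it requires no separation of the resonant sites.

\begin{lemma}\label{barrier}
If $q_i^{10}\le M$ and $l_0\ge q_i^{10}$, then $[l_0,l_0+C_1q_i]$ contains a barrier of length $q_i$.
\end{lemma}

\begin{proof}
We argue by induction on $i$ and write $Q=q_i$. Given a window $I$ of length $Q$, choose windows $I^\circ=J_0\subset\dots\subset J_{201}\subset I$, each exceeding the previous one by at least $Q/1000$ on both sides. Put $y_\nu:=\|P_{J_\nu}\xi\|_1$. It suffices to find $I$ such that
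\begin{equation}\label{rec}
y_\nu\le CQ^9\|P_IL\xi\|+CQ^{-1}y_{\nu+1}+CQ^{-201}\|\xi\|_1,\qquad0\le\nu\le200 .
\end{equation}
Iteration then gives $y_0\le CQ^9\|P_IL\xi\|+CQ^{-201}\|\xi\|_1$, with $C$ independent of $i$. So $I$ is a barrier when $\e$ is small.

Let $i=0$. Modulo $\Z$, the sequence $\om l$ moves by steps of size $|\om-1|\in[\e/3,2\e]$. Within $3/\e+1$ steps it comes within $\e$ of $1/2$. So $[l_0,l_0+C_1Q]$ contains a window $I$ of length $Q$ on which $\dist(\om l,\Z)\ge1/4$. There $|\om^2l^2-j^2|\ge(\om l+j)/4$ for all integers $j\ge0$. Expanding in $\sin jx$ or $\cos jx$ and using \eqref{decay}, we get
\[
y_\nu\le C\|P_{J_\nu}(L-B)\xi\|\le C\|P_IL\xi\|+C\e y_{\nu+1}+CQ^{-210}\|\xi\|_1 .
\]
This implies \eqref{rec}.

Let $i\ge1$ and $q=q_{i-1}=\sqrt Q$. Take the window $I$ of length $Q$ given by Lemma \ref{window}. By induction there are barriers $I_1,I_2$ of length $q$, one on each side of $J_\nu$, lying within distance $C_1q+1$ of it. Let $J\supset J_\nu$ join their midpoints, and put $\xi':=P_{J_{\nu+1}}\xi$. The set $J\cup I_1\cup I_2$ is at distance at least $Q/2000$ from $J_{\nu+1}^c$. Hence
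\[
\|P_{J\cup I_1\cup I_2}L\xi'\|\le\|P_IL\xi\|+CQ^{-210}\|\xi\|_1 .
\]
Lemma \ref{window}, applied to $P_J\xi'$, and \eqref{cut}, applied to $\xi'$, now give
\[
y_\nu\le CQ^4\|LP_J\xi'\|
\le CQ^4\Big[q^{10}\big(\|P_IL\xi\|+Q^{-210}\|\xi\|_1\big)+q^{-200}y_{\nu+1}\Big].
\]
Since $q^{10}=Q^5$, this implies \eqref{rec}.
\end{proof}

\begin{proposition}\label{inverse}
Assume \eqref{DC} and $\lambda\notin\mathcal B_M(u)$. There is a real linear operator $G$, defined on the range of $P_{M/10}$ in $L^2$, such that $Gf=P_MGf$ satisfies the boundary conditions and
\[
|Gf|_0\le CM^6\|f\|,\qquad\|D_uF(\lambda,u)Gf-f\|\le CM^{-5}\|f\| .
\]
\end{proposition}

\begin{proof}
Put $f':=P_{M/5}(Ef)$ and $\xi:=L_M^{-1}f'$. Then $\|\xi\|\le CM^4\|f\|$. We have $\xi_{xx}=\om^2\xi_{tt}+P_MB\xi-f'$ and $\|\xi_x\|^2\le\|\xi\|\,\|\xi_{xx}\|$. These give
\[
\|\xi\|_1\le CM^5\|f\|,\qquad|\xi|_0\le CM^6\|f\| .
\]
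Let $q$ be the largest $q_i$ with $q_i^{10}\le M/5$, so that $q^{20}>M/5$. Lemma \ref{barrier} with $l_0=M/4$ gives a barrier $I\subset(M/5,M/2)$ of length $q$. Let $J=-J$ join the midpoints of $-I$ and $I$. We have $P_JL\xi=f'$ and $P_{\pm I}L\xi=0$. So \eqref{cut} gives
\[
\|LP_J\xi-f'\|\le Cq^{-200}\|\xi\|_1\le CM^{-5}\|f\| .
\]
Define $Gf:=P_M(EP_J\xi)$. As $|E(u)|_{220}\le C$, both $\|Ef-f'\|$ and $|Gf-EP_J\xi|_2$ are at most $CM^{-200}\|f\|$. The operator $D_uF=E^{-1}LE^{-1}$ is bounded from $|\cdot|_2$ to $\|\cdot\|$, and the claim follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{iter}

We first estimate the set $\mathcal D_M\subset\Lambda$ where \eqref{DC} fails. No $l\le1/(4\e)$ contributes, since then $\dist(\om l,\Z)=|\om-1|l\ge\e/3$. Each larger $l$ contributes at most $C\e l$ intervals of length at most $C\e^2l^{-3}$. So $\mathcal D_M$ has at most $CM^2$ components, and
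\begin{equation}\label{Dmeas}
\operatorname{meas}\bigcup_M\mathcal D_M\le C\e^4 .
\end{equation}

We construct numbers $M_j$, integers $a_j\ge500$, decreasing closed sets $\mathcal A_j\subset\Lambda$, and controlled curves $u_j=P_{M_j}u_j$ defined on all of $\Lambda$. The errors $f_j(\lambda):=F(\lambda,u_j(\lambda))$ will satisfy
\begin{equation}\label{ind}
\|f_j\|+M_j^{-12}\|\partial_\lambda f_j\|\le M_j^{-a_j}\qquad\text{on }\mathcal A_j .
\end{equation}

Start with $M_0:=\e^{-11}$, $a_0:=500$, $\mathcal A_0:=\Lambda$ and $u_0:=P_{M_0}\bar u$. The difference $u_0-\bar u$ and its $\lambda$-derivative are smaller than any power of $\e$, in every norm $|\cdot|_r$. So \eqref{ind} follows from Proposition \ref{formal} and the choice of $m$.

\medskip\noindent\textbf{The inductive step.} Write $a=a_j$ and put
\[
M=M_{j+1}:=M_j^{1+1/(a+1)},\qquad\rho:=M^{-12},
\]
\[
\mathcal A_{j+1}:=\big\{\lambda:\ [\lambda-2\rho,\lambda+2\rho]\subset
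\mathcal A_j\setminus(\mathcal B_M(u_j)\cup\mathcal D_M)\big\}.
\]
Let $\psi_i(\lambda)=\psi(\lambda/\rho-i)$, $i\in\Z$, be a smooth partition of unity with $\operatorname{supp}\psi\subset[-1,1]$. Keep the indices $i$ for which $\operatorname{supp}\psi_i$ meets $\mathcal A_{j+1}$. For these, $\operatorname{supp}\psi_i\subset\mathcal A_j$, and Proposition \ref{inverse} gives an operator $G_i$ at the point $\lambda=i\rho$. Define
\[
h:=-\sum_i\psi_i\,G_iP_{M/10}f_j,\qquad u_{j+1}:=u_j+h .
\]
By the \emph{size} of a function of $\lambda$ we mean its norm plus $\rho$ times the norm of its $\lambda$-derivative. Sizes are submultiplicative, and the $\psi_i$ have bounded size. Thus, on all of $\Lambda$,
\begin{equation}\label{h}
|h|_r+\rho|\partial_\lambda h|_r\le C_rM^{6+r}M_j^{-a}.
\end{equation}
Since $M\le M_j^2$ and $a\ge500$, this gives
\begin{equation}\label{h2}
|h|_{220}+|\partial_\lambda h|_{220}\le M_j^{-1}.
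\end{equation}

On $\mathcal A_{j+1}$ we have $\sum\psi_i=1$ and $\sum\psi_i'=0$. So the following identity holds there, together with its $\lambda$-derivative:
\[
f_{j+1}=(1-P_{M/10})f_j+\sum_i\psi_i\big(1-D_uF(\lambda,u_j)G_i\big)P_{M/10}f_j+\mathcal Q .
\]
Here $\mathcal Q$ is the quadratic Taylor remainder. We estimate the $L^2$ sizes of the three terms.

By Bernstein's inequality, $u_j$ has size at most $C_rM_j^{r+2}$ in $|\cdot|_{r+2}$. By Moser's composition estimates, $f_j$ obeys the same bound in $H^r(\T;L^2)$. So the first term has size at most $C_rM^{-r}M_j^{r+2}$. For $r=(a+1)(a+5)$ this is $C_rM_j^{-a-3}$.

On the range of $P_{M/10}$, the operator $1-D_uF(\lambda,u_j)G_i$ has norm at most $CM^{-5}$ at $\lambda=i\rho$. Its $\lambda$-derivative has norm at most $C\e^{-1/2}M^8\le M^9$. On $\operatorname{supp}\psi_i$ its size is therefore at most $CM^{-3}$. So the second term has size at most $CM_j^{-a-3}$.

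By \eqref{h} with $r=3$, the size of $\mathcal Q$ is at most $C(M^9M_j^{-a})^2\le CM_j^{-a-3}$.

Consequently there is a non-decreasing function $M_*(a)$, independent of $\e$ and $j$, such that $M_j\ge M_*(a)$ implies $M_{j+1}\ge2M_j$ and
\[
\|f_{j+1}\|+\rho\|\partial_\lambda f_{j+1}\|\le M_j^{-a-2}=M_{j+1}^{-a-1}\qquad\text{on }\mathcal A_{j+1}.
\]
Take $\e$ so small that $M_0\ge M_*(500)$. Put $a_{j+1}:=a_j+1$ if $M_{j+1}\ge M_*(a_j+1)$, and $a_{j+1}:=a_j$ otherwise. Then $M_j\ge M_*(a_j)$ and \eqref{ind} hold at every step, and $a_j\to\infty$. By \eqref{h2} and $\sum M_j^{-1}\le2\e^{11}$, all the $u_j$ are controlled.

\medskip\noindent\textbf{Convergence.} Since $a_j\to\infty$, \eqref{h} shows that $u_j$ converges in every norm $|\cdot|_r$. For $\lambda\in\mathcal A_\infty:=\bigcap\mathcal A_j$ the limit satisfies
\[
F(\lambda,u)=0,\qquad u=\delta v_0+O(\delta^2)\quad\text{in }C^1 .
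\]
As shown in Section 1, $u(\om t,x)$ then solves \eqref{WM} and, after a time translation, has the form \eqref{shape}.

The equation expresses $u_{xx}$ as a smooth function of $u,u_t,u_{tt},u_x$. By induction $u\in C^\infty(\T;H^k(0,\pi))$ for every $k$. In case (N) the even extension of $u$ belongs to $C^\infty(\T;H^2(\T))$ and solves the same equation, so it is smooth too.

\medskip\noindent\textbf{The measure estimate.} By Proposition \ref{eigen}, the set $\mathcal A_j\setminus(\mathcal B_M(u_j)\cup\mathcal D_M)$ has at most $C\sum_{i\le j+1}M_i^2\le CM^2$ components. Shrinking them by $2\rho$ at each end costs at most $CM^{-10}$ in measure. With Proposition \ref{eigen} and \eqref{Dmeas} we obtain
\[
\operatorname{meas}(\Lambda\setminus\mathcal A_\infty)\le C\e^4+C\sum_jM_j^{-2}\le C\e^4 .
\]
Let $\mathcal W$ consist of the numbers $\sqrt{1+s\lambda}$ with $\lambda\in\mathcal A_\infty$, as $\e$ runs over all sufficiently small powers of $1/2$. These numbers are irrational by \eqref{DC}. Summing over $\e$ gives \eqref{meas}. \qed

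\end{document}
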